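\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,fullpage,hyperref}
\numberwithin{equation}{subsection}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}
\newcommand{\on}{\operatorname}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}
\newcommand{\bC}{\mathbb C}\newcommand{\bR}{\mathbb R}\newcommand{\bF}{\mathbb F}\newcommand{\bD}{\mathbb D}
\newcommand{\cC}{\mathcal C}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}\newcommand{\cS}{\mathcal S}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\cZ}{\mathcal Z}\newcommand{\fm}{\mathfrak m}
\newcommand{\dG}{\check G}\newcommand{\dT}{\check T}\newcommand{\dg}{\check{\mathfrak g}}
\newcommand{\Bun}{\on{Bun}}\newcommand{\LS}{\on{LS}}\newcommand{\Hom}{\on{Hom}}\newcommand{\End}{\on{End}}
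\newcommand{\uHom}{\underline{\on{Hom}}}\newcommand{\Sym}{\on{Sym}}\newcommand{\Spec}{\on{Spec}}
\newcommand{\Vect}{\on{Vect}}\newcommand{\Sh}{\on{Sh}}\newcommand{\QCoh}{\on{QCoh}}
\newcommand{\Sing}{\on{SS}}\newcommand{\ori}{\mathrm{or}}\newcommand{\muhom}{\mu\mathrm{hom}}

\begin{document}

\title{Hecke Eigensheaves on Non-Orientable Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ben-Zvi and Nadler proposed a geometric Langlands correspondence for real algebraic curves. We prove the existence and uniqueness of the Hecke eigensheaves that it predicts, for curves of genus at least three without real points, for simply connected groups of every type, and for geometrically irreducible local systems that lift to the simply connected cover of the dual group. Over this locus the conjectured equivalence follows, up to a twist by an Azumaya algebra. The proof is microlocal. It uses neither D-modules nor the geometric Langlands equivalence for complex curves.
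\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth projective geometrically connected curve over $\bR$, of genus $g\ge3$ and without real points. Its closed points form a non-orientable surface $\Sigma$ with $k=g+1$ cross-caps. Let $G$ be a split simply connected semisimple group, with dual group $\dG$.

\subsection{The real Betti geometric Langlands conjecture}
The $G$-bundles on $X$ form a real analytic stack $\Bun_G(\Sigma)$. Ben-Zvi and Nadler \cite{BN} predict that Langlands duality extends to unoriented surfaces, as a Hecke-linear equivalence
\begin{equation}\label{eq:conj}
\Sh_{\on{Nilp}}(\Bun_G(\Sigma))\simeq\on{IndCoh}_{\on{Nilp}}(\LS_{\dG}(\Sigma)).
\end{equation}
Write $\cC$ for the left-hand side. For a $\dG$-local system $\sigma$ on $\Sigma$, let $\cC_\sigma$ be the category of Hecke eigensheaves in $\cC$ with eigenvalue $\sigma$. The basic prediction of \eqref{eq:conj} is that $\cC_\sigma\simeq\Vect$ when $\sigma$ is irreducible and unobstructed.

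\subsubsection{} For complex curves the corresponding equivalence is proved in \cite{GLC}, through D-modules and Kac--Moody localization. F\ae rgeman and Kj\ae rsgaard \cite{FK} ask for topological explanations of its topological consequences, and give one for the independence of the automorphic category of the complex structure. Their proof uses the non-vanishing of Whittaker coefficients \cite{FR}, which rests on the perverse t-structure.

For real curves a topological argument is the only kind available, since $\Bun_G(\Sigma)$ is not a complex stack. In particular it carries no middle perverse t-structure. The case of the twistor line has been studied for its relation to real groups; see \cite{BN,Ch}. That curve has no irreducible local systems.

\subsection{Main results}
Let $\LS^\circ\subset\LS_{\dG}(\Sigma)$ be the open substack of those $\sigma$ that are irreducible on $X(\bC)$ and lift to the simply connected cover of $\dG$. The obstruction to lifting lies in $\pi_1(\dG)/2$, so the second condition is vacuous in types $A_{2n}$, $E_6$, $E_8$, $F_4$ and $G_2$.

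\begin{thm}\label{t:A}
Let $\sigma\in\LS^\circ(\bC)$. Then $\cC_\sigma\simeq\Vect$. The generator $\on{Aut}_\sigma$ is a constructible complex, and its stalks and costalks vanish outside an open substack of finite type.

Moreover, the restriction of $\cC$ to $\LS^\circ$ is the category of modules over a derived Azumaya algebra on $\LS^\circ$. In particular, it is \'etale locally equivalent to $\QCoh(\LS^\circ)$.
\end{thm}

This is not the whole of \eqref{eq:conj}. We do not trivialize the Azumaya algebra, or describe $\cC$ over the reducible locus. We also do not treat non-liftable local systems or curves with real points.

\subsubsection{} Two intermediate results are of independent interest. Theorem \ref{t:van} is a vanishing theorem for symmetric powers of averaging functors, for every $G$. It is of the kind conjectured for $GL_n$ and complex curves in \cite{FGV} and proved there in \cite{Ga}. Theorem \ref{t:fin} says that Hom spaces between compact objects of $\cC$ are finitely generated over the excursion algebra, away from the singularities of $\LS_{\dG}(\Sigma)$.

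\subsection{Strategy of the proof}
We compute $\cC_\chi$ for a generic local system $\chi$ of the dual torus, and then deform $\chi$. That eigensheaves should arise by deforming Eisenstein series is the point of view of \cite{BG}.

\subsubsection{} To deform eigensheaves we use the Chern class of the determinant line bundle. It commutes with Hecke functors only up to the Casimir tensor, and this allows us to lift vector fields on $\LS_{\dG}(\Sigma)$ to flows on $\cC$. The construction is an elementary form of the action of Hochschild cochains described by Beraldo \cite{Be}, which is based on the derived Satake equivalence \cite{BF}.

\subsubsection{} The category $\cC_\chi$ is computed on very unstable bundles, by comparing the Harder--Narasimhan order with the weights of $\on{Aut}(\chi)$. Without a t-structure, however, Nakayama's lemma fails at $\chi$. There could be further eigensheaves that specialize to a non-split extension with semisimplification $\chi$, but not to $\chi$ itself. Using the game of polytopes of \cite{FK}, we sort these into orthogonal families indexed by the facets of the root polytope. The Weyl group permutes the families and fixes none. On the other hand, purity of the branch locus at the trivial local system shows that it fixes all of them. So they do not exist. Simple connectivity plays a comparable role in the last paper of \cite{GLC}.

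\subsection{Structure of the paper}
Part 1 proves the vanishing and finiteness theorems. Part 2 treats constant terms and flows. Part 3 proves Theorem \ref{t:A} by induction on the semisimple rank.

\section{Notation and conventions}

\subsubsection{Groups} For the induction we allow $G$ to be any split reductive group with simply connected derived group. The center $Z(\dG)$ is then a torus. We fix $T\subset B$, with coweight lattice $\Lambda$ and Weyl group $W$. The letter $L$ denotes a standard Levi subgroup.

\subsubsection{Bundles} Put $M=\Bun_G(\Sigma)$. Its covectors are the Higgs fields on $X$ defined over $\bR$. All degrees are even because $X(\bR)=\emptyset$, and we divide them by two. An open substack of $M$ is \emph{bounded} if it lies in a substack of finite type. The basic bounded open substacks are quotients of semi-algebraic manifolds by some $GL_N(\bC)$.

\subsubsection{Sheaves}\label{ss:sheaves} All functors are derived. Coefficients lie in a field $K\supset\bC$, which we enlarge freely, or in a regular $\bC$-algebra $S$. We use \cite{KS} for microlocal sheaf theory. A sheaf is \emph{finite} if it is weakly constructible with perfect stalks. It is \emph{bounded} if, on the part of $M$ of each degree, its stalks vanish outside a bounded open substack.

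Let $\cF$ be finite, bounded and of one degree. A simplicial atlas shows the following. If $\cF'$ is finite, each $\on{Ext}^i(\cF,\cF')$ is finitely generated and commutes with flat extension of scalars. Also, $\Hom(\cF,-)$ commutes with filtered colimits of sheaves that are constructible for one stratification and locally uniformly bounded below.

\subsubsection{Satake}\label{ss:satake} Complex conjugation acts on the Satake category of \cite{MV} through an inner involution of $\dG$. As $Z(\dG)$ is a torus, this involution is conjugation by an element of order at most two. We choose one. The conjugation-equivariant Satake category is then $\on{Rep}(\dG\times\{\pm1\})$. So each $V\in\on{Rep}(\dG)$ gives a Satake sheaf $\cS_V$ over $\Sigma$, and the sign character gives the orientation sheaf $\ori$. The constant term functor on Satake categories determines such a choice for each $L$, and we always use that one.

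\subsubsection{Local systems} Write $\pi=\pi_1(\Sigma,x_0)=\langle a_1,\dots,a_k\mid a_1^2\cdots a_k^2\rangle$, with $k\ge4$. Put $R=\Hom(\pi,\dG)$, $\LS=R/\dG$ and $\cZ=\cO(R)^{\dG}$. A point $\sigma$ is \emph{smooth} if $H^2(\Sigma,\dg_\sigma)=H^0(\Sigma,\dg_\sigma\otimes\ori)^*$ vanishes. It is \emph{irreducible} if it lies in no proper parabolic subgroup, and \emph{central} if it takes values in $Z(\dG)$. Central points are smooth, because $\Sigma$ is not orientable.

\subsubsection{Linear categories}\label{ss:lin} We use two standard facts about compactly generated categories that are linear over a Noetherian base. A non-zero object has a non-zero fiber at some field-valued point. An exceptional object of the fiber at a regular point lifts uniquely to all infinitesimal neighborhoods of that point, since the obstructions lie in its positive Ext groups.

\part{}

\section{Automorphic Sheaves on a Real Curve}

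\subsection{Hecke kernels}
For $V\in\on{Rep}(\dG^I)$ we have the Hecke functor
\[
H_V\colon\Sh(M)\to\Sh(M\times\Sigma^I),\qquad \cF\mapsto q_*(\cS_V\otimes p^*\cF).
\]
These functors form an action of the symmetric monoidal category $\on{Rep}(\dG)_{\on{Ran}(\Sigma)}$, whose objects we call \emph{kernels}; see \cite{AGKRRV} or \cite[\S9]{FK}. For a constructible sheaf $E$ on $\Sigma$ and $V\in\on{Rep}(\dG)$, let $H(E,V)$ be the kernel $R\Gamma(\Sigma,E\otimes H_V)$. The maps $\Delta_*\bC\to E\boxtimes\bD E\to\Delta_*\ori[2]$ exhibit $H(\bD E,V^*)$ as its dual.

\subsubsection{}\label{ss:SS} Let $\Delta_V(\varphi,\eta)$ be the invariant polynomial on $\mathfrak g^*\times\bC$ that restricts on $\mathfrak t^*\times\bC$ to $\prod_\nu(\eta-\langle\nu,\varphi\rangle)$. Here $\nu$ runs over the weights of $V$, with multiplicity.

Let $Y_\lambda$ be the stratum of modifications of type $\lambda$. By \cite{NY}, its conormal bundle in $M\times M\times\Sigma$ consists, for suitable sign conventions, of the triples $(\varphi,\varphi',\eta)$ with $\varphi=\varphi'$ away from $x$ and $\eta=\langle\lambda,\varphi(x)\rangle$. The computation is local at $x$, so it applies to $\Sigma$. Locally, $\cS_V\otimes p^*\cF$ is an external product. Hence:
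\begin{equation}\label{eq:SS}
\begin{gathered}
\text{if }(\varphi',x,\eta)\in\Sing(H_V\cF),\text{ then }\Delta_V(\varphi'(x),\eta)=0,\\
\text{and }\varphi'\text{ agrees away from }x\text{ with an element of }\Sing(\cF).
\end{gathered}
\end{equation}

\subsection{Nilpotent sheaves}
Let $\cC=\cC(G)$ be the category of sheaves on $M$ with nilpotent singular support. The nilpotent cone is isotropic and semi-algebraic, so these sheaves are weakly constructible for a fixed stratification. The inclusion of $\cC$ preserves limits and colimits; let $\mathsf P$ be its left adjoint.

The stalk at $b\in M$ is corepresented by a compact object $\delta_b\in\cC$. It is $\mathsf P$ of a finite sheaf, namely of the $!$-pushforward of the relative dualizing sheaf of a small ball in a smooth chart. The objects $\delta_b$ generate $\cC$.

\subsubsection{} By \eqref{eq:SS}, kernels preserve $\cC$. Passing to adjoints, we see that dualizable kernels commute with $\mathsf P$. Also, $H_V\cF$ is locally constant along $\Sigma^I$ for $\cF\in\cC$. As in \cite{NY}, it follows formally that $\QCoh(\LS)$ acts on $\cC$. The algebra $\cZ$ acts by excursion operators.

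For $Y\to\LS$ put $\cC_Y=\cC\otimes_{\QCoh(\LS)}\QCoh(Y)$. For $\sigma\in R(K)$, the objects of $\cC_\sigma$ are the \emph{eigensheaves} with eigenvalue $\sigma$. They satisfy $H_V\cF\simeq\cF\boxtimes V_\sigma$. We write $\cG_\sigma\in\cC_\sigma$ for the fiber of $\cG\in\cC$.

\subsubsection{}\label{ss:dual} Verdier duality is a tensor anti-equivalence of the equivariant Satake category. So it takes eigensheaves for $\sigma$ to eigensheaves for some $\sigma'$. Here $\sigma'$ is obtained from $\sigma$ by applying an automorphism of $\dG$ and multiplying by a central local system.

We need a converse to \eqref{eq:SS}. The argument adapts that of \cite[Thm.~14.4.3]{AGKRRV}.

\begin{lem}\label{l:conv}
Let $V$ be faithful with trivial determinant. Let $\cF$ be weakly constructible, and suppose $H_V\cF$ is locally constant along a non-empty open subset of $\Sigma$. Then $\cF\in\cC$.
\end{lem}

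\begin{proof}
By fusion the hypothesis passes to the summands of $V^{\otimes m}$, hence to all representations. Suppose $\varphi\in\Sing(\cF)$ is not nilpotent. We may take $\varphi$ to be a smooth point of the Lagrangian $\Sing(\cF)$. Choose $x$ in the open set such that $\varphi(x)$ has semisimple part $a\neq0$. Choose a coweight $\lambda$ with the same centralizer as $a$ and with $\langle\lambda,a\rangle\ne0$. Trivialize the bundle near $x$ so that $\varphi$ takes values in this centralizer. The modification $z^\lambda$ then gives a point $y\in Y_\lambda$ and a conormal vector $(\varphi,\varphi',\langle\lambda,a\rangle)$.

The operator $\on{ad}\varphi$ is invertible on the tangent space at $z^\lambda$ of the Schubert cell. So both projections from the conormal bundle to $T^*M\times\Sigma$ are \'etale at this vector. Let $f$ be a function on $M\times\Sigma$ that vanishes at $q(y)$, with differential $(\varphi',\langle\lambda,a\rangle)$ and generic Hessian there. Then $y$ is a non-degenerate critical point of $q^*f$ for the sheaf $\cS_{V_\lambda}\otimes p^*\cF$, which near $y$ is a shift of $p^*\cF$. Its Morse group is non-zero. It is a direct summand of $(R\Gamma_{f\ge0}H_{V_\lambda}\cF)_{q(y)}$, because $q$ is proper. Since $\langle\lambda,a\rangle\neq0$, this contradicts local constancy.
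\end{proof}

\section{The Vanishing Theorem}

\subsection{The singular support of Laumon's sheaf}
Let $U\subset\Sigma$ be a proper open subset. Let $\on{Gr}_d\to U^{(d)}$ be the space of modifications of a fixed bundle along a divisor of degree $d$. Push $\cS_{V^{\boxtimes d}}$ forward to $\on{Gr}_d$ and take invariants of the symmetric group. Call the result $\mathcal L_{V,d}$.

Locally, $\on{Gr}_d$ is a complex space and $\mathcal L_{V,d}$ is perverse up to shift. Over the divisor $\sum d_ix_i$ it restricts to $\boxtimes_i\,\cS_{\Sym^{d_i}V}$. Stratify $\on{Gr}_d$ by the multiplicities $d_i$ and the relative positions $\lambda_i$. Gauge transformations and coordinate changes act transitively on the strata, so this is a Whitney stratification. Call a stratum \emph{essential} if the normal Morse group of $\mathcal L_{V,d}$ along it is non-zero.

\subsubsection{} Let $M_N$ be the stack of bundles with a structure of level $N$ at a point outside $U$. For $N\gg0$ the support of $\mathcal L_{V,d}$ immerses into $M_N\times U^{(d)}$. A covector over the divisor $D$ is a pair $(\varphi,\eta)$, where $\varphi$ is a Higgs field with a pole at the level point and $\eta\in H^0(\omega_X|_D)$. By \S\ref{ss:SS}, it is conormal to the stratum exactly when $\varphi$ is also regular along $D$ on the unmodified bundle and
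\begin{equation}\label{eq:mom}
d_i\,\eta(x_i)=\langle\lambda_i,\varphi(x_i)\rangle\quad\text{for all }i.
\end{equation}
The singular support of $\mathcal L_{V,d}$ is the closure of the union of the conormal bundles of the essential strata.

For $d=1$ the next result, and its proof by torus localization, are due to Evens and Mirkovi\'c \cite{EM}.

\begin{prop}\label{p:ess}
On an essential stratum we have $\lambda_i=d_i\nu_i$, where $\nu_i$ is a weight of $V$ of multiplicity at least $d_i$. Consequently, $\Delta_V(\varphi,\eta)$ vanishes on the subscheme $D$ for every $(\varphi,\eta)\in\Sing(\mathcal L_{V,d})$.
\end{prop}

\begin{proof}
The first assertion is local and compatible with factorization. So we may work with $\bC\subset\mathbb P^1$, at the $T$-fixed point $(z^\lambda,d\cdot0)$. Take the conormal vector $\xi=(a\,dz,\eta)$ with $a\in\mathfrak t^*$ generic, and with $\eta'(0)\neq0$ if $d\ge2$.

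\step1 We show that $\xi$ is not a limit of vectors conormal to other strata. A nearby Higgs field is regular semisimple near $0$. A gauge transformation close to the identity conjugates it to some $\varphi_T$ with values in $\mathfrak t^*$. The modifications on which $\varphi_T$ remains regular are the $\prod(z-x_i)^{\lambda_i}$ with $\lambda_i\in\Lambda$, and near our point $\sum\lambda_i=\lambda$. Passing to the limit in \eqref{eq:mom} gives $\lambda_i/d_i=\lambda/d$, since $a$ is generic. So $\eta-\langle\lambda/d,\varphi_T\rangle$ vanishes at every $x_i$. If there were two points $x_i$, we would get $\eta'(0)=0$ in the limit. If there is one, we are on the original stratum.

\step2 Choose a $T$-stable normal slice whose fixed locus is given by $\sum d_ix_i=0$, and a $T$-invariant holomorphic function with differential $\xi$. By Step 1 the Morse group is the vanishing cohomology of this function on the slice. It lies in a single degree, so it is detected by its Euler characteristic. The latter may be computed on the $T$-fixed locus.

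The stalk of $\cS_{V'}$ at $z^\mu$ has Euler characteristic $\pm\dim V'_\mu$, with a sign that is constant on connected components. List the weights of $V$ as $\nu_1,\dots,\nu_n$. Then on the fixed locus the stalk Euler characteristic of $\mathcal L_{V,d}$ is, up to sign, the pushforward of the function $1$ along the finite map from
\[
\bigsqcup\ \bC^{(e_1)}\times\dots\times\bC^{(e_n)},\qquad \textstyle\sum e_j=d,\quad\sum e_j\nu_j=\lambda .
\]
On such a product, the differential of our function at the origin has components $\eta-\langle\nu_j,a\rangle$ modulo $z^{e_j}$. This covector kills the translation direction, so it vanishes on the slice only if it vanishes. That forces $e_j\le1$ for all $j$, and $\nu_j=\lambda/d$ whenever $e_j=1$. In all other cases there are no vanishing cycles. This proves the first assertion.

\step3 The last assertion is a closed condition, so we check it on the conormal bundle of an essential stratum. Near $x_i$ write the modification as $z^{d_i\nu_i}$. Since $\varphi$ is regular on both bundles, modulo $z^{d_i}$ it lies in the parabolic subalgebra defined by $\nu_i$. On that subalgebra $\Delta_V$ is divisible by $(\eta-\langle\nu_i,\varphi\rangle)^{d_i}$. By \eqref{eq:mom} this factor is divisible by $z^{d_i}$.
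\end{proof}

\subsection{Vanishing}
Fix distinct points $x,y\in\Sigma$ and put $U=\Sigma\setminus\{x,y\}$. Let $E$ be a local system of free $S$-modules of rank $r$ on $\Sigma$. Let $E'=j_{x!}j_{y*}(E|_U)$.

\begin{thm}\label{t:van}
The kernel $\Sym^dH(E',V)$ acts by zero on $\Sh(M)$ for $d>kr\dim V$.
\end{thm}

\begin{proof}
Let $h$ be a harmonic function on $U$ that equals $\log|z|$ near $x$ and $-\log|z|$ near $y$, in suitable coordinates. Put
\[
\Gamma=\{(x_1,\dots,x_d,t)\in U^d\times\bR:\ \textstyle\sum h(x_i)\le t\}\subset\Sigma^d\times\bR .
\]
Given $\cF$, push $\bC_\Gamma\otimes E^{\boxtimes d}\otimes H_{V^{\boxtimes d}}\cF$ forward to $M\times\bR$ and take invariants. Call the result $\mathcal K$.

\step1 We show that $\mathcal K=0$. Suppose $(\varphi,\tau)\in\Sing(\mathcal K)$ with $\tau\ne0$. By properness this covector comes from a point of the Hecke stack, lying over a divisor $D$.

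First, $D\subset U$. Indeed, on the convolution stack our sheaf is locally an external product with $\bC_\Gamma$. Near $x_i=x$ or $x_i=y$, the set $\Gamma$ is preserved by the sum or difference of $\partial_t$ and the radial vector field in $x_i$. The radial field vanishes at the center, so $\tau=0$ there.

On $U^{(d)}$ the function $\sum h(x_i)$ is smooth, because $h$ is harmonic, and its differential is $2\partial h|_D$. Locally our sheaf is obtained from $\cF\boxtimes\mathcal L_{V^{\oplus r},d}$ by cutting along $\Gamma$. By Proposition \ref{p:ess}, $\Delta_V(\varphi,\pm2\tau\,\partial h)^r$ vanishes on $D$. This is a meromorphic section of $\omega_X^{\otimes m}$, where $m=r\dim V$, with poles of order exactly $m$ at $x$ and $y$. It is non-zero, and it has $m(g-1)+2m=km$ zeros on $\Sigma$. This contradicts $d>km$.

So $\mathcal K$ is pulled back from $M$. Its $!$-pushforward to $M$ is zero, since the non-empty fibers of $\Gamma\to\Sigma^d$ are closed rays. Hence $\mathcal K=0$.

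\step2 Let $\Gamma_t$ be the fiber of $\Gamma$ at $t$. There are compatible restriction maps $(j_{x!}j_{y*}\bC)^{\boxtimes d}\to\bC_{\Gamma_t}$. Evaluate them on a product of small closed discs, each centered at $x$, centered at $y$, or contained in $U$. If one disc is centered at $x$, both sides vanish, as we see by integrating over half-open radial intervals. Otherwise, for $t\gg0$, the trace of $\Gamma_t$ is compact and is a deformation retract of the trace of $U^d$. So the maps are isomorphisms on each such product for $t\gg0$.

By the local product structure on the convolution stack, it follows that $\Sym^dH(E',V)\cF=\lim_{t\to\infty}\mathcal K|_t=0$.
\end{proof}

\section{Finite Generation}

\subsection{A constructible projector}
Fix a faithful $V$ with trivial determinant, and put $n=\dim V$. Let $\Theta$ be a non-zero local system of finite free $S$-modules on $\Sigma$ whose fiber at $x_0$ is generated over $S[\pi]$ by one element, written $1$. We construct a kernel that forces $V$ to be a quotient of $\Theta^{\oplus n}$. Unlike Beilinson's projector, it preserves finite sheaves.

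\subsubsection{} Fix $y\neq x_0$ and put $C=H(j_{y!}\Theta\otimes\ori[2],V^*)$. For $x\ne y$ the costalk at $x$ gives a map $\Theta_x\otimes H_{V^*,x}\to C$, with cone $C'_x$. By Theorem \ref{t:van} there is a $d_0$, independent of $x$, such that $\Sym^dC'_x$ acts by zero for $d>d_0$.

Transporting $1$ to $x$ along a path gives $e_x\colon H_{V^*,x}\to C$. Let $C_x$ be its cone.

Let $N_m\subset T^*M$ be the closed cone of those $\varphi$ for which $\eta^m$ divides $\Delta_V(\varphi,\eta)$ identically on $X$. Then $N_0=T^*M$ and $N_{n+1}=\emptyset$. By \eqref{eq:SS}, kernels preserve the condition $\Sing\subset N_m$.

\begin{lem}\label{l:cyc}
Let $\cF$ be finite with $\Sing(\cF)\subset N_m$, and let $\varphi\in N_m\setminus N_{m+1}$. Let $\Sigma'\subset\Sigma\setminus y$ be the cofinite set on which the coefficient of $\eta^m$ in $\Delta_V(\varphi,\eta)$ is non-zero. Then $\varphi\notin\Sing(\Sym^d(C_x)\cF)$ for $x\in\Sigma'$ and $d>d_0$.
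\end{lem}

\begin{proof}
Fix a sheaf $\cF_0$ and put $\mu(-)=H^*\muhom(\cF_0,-)_\varphi$. We claim that for any finite $\cF'$ with $\Sing(\cF')\subset N_m$,
\begin{equation}\label{eq:image}
\Theta_x\otimes\mu(H_{V^*,x}\cF')\ \text{ and }\ 1\otimes\mu(H_{V^*,x}\cF')\ \text{ have the same image in }\mu(C\cF').
\end{equation}
Granting this, $\mu(C_x\cF')\to\mu(C'_x\cF')$ is injective. Replacing one factor at a time, we find that $\mu(C_x^{\otimes d}\cF)\to\mu(C_x'^{\otimes d}\cF)$ is injective. So $\mu(\Sym^d(C_x)\cF)=0$. Taking $\cF_0=\Sym^d(C_x)\cF$ proves the lemma.

To prove \eqref{eq:image}, put $\mathcal H=H_{V^*}\cF'\otimes\ori[2]$. For a sheaf $\mathcal H'$ on $M\times\Sigma$, let $\mathcal M(\mathcal H')$ be the restriction of $\muhom(\cF_0\boxtimes\bC_\Sigma,\mathcal H')$ to $\{\varphi\}\times0_\Sigma$. By the proper direct image formula \cite[\S4.4]{KS}, $H^*(\Sigma,\mathcal M(\mathcal H'))$ is $\mu$ of the pushforward of $\mathcal H'$ to $M$. So the map in \eqref{eq:image} factors as
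\[
\Theta_x\otimes\mu(i_x^!\mathcal H)\to\Theta_x\otimes H^*(i_x^!\mathcal M(\mathcal H))\to H^*_c(\Sigma',\Theta\otimes\mathcal M(\mathcal H))\to\mu(C\cF').
\]

Let $x'\in\Sigma'$. By \eqref{eq:SS}, near $(\varphi,x',0)$ the set $\Sing(\mathcal H)$ lies in $T^*M\times0_\Sigma$. So $\mathcal H$ is microlocally isomorphic there to a sheaf pulled back from $M$ \cite[Prop.~6.6.2]{KS}. This has two consequences.

First, $\mathcal M(\mathcal H)$ is locally constant on $\Sigma'$. Second, the stalk of $\muhom(\cF_0\boxtimes\bC_x,\mathcal H)$ at $(\varphi,x,0)$ maps isomorphically to $i_x^!\mathcal M(\mathcal H)$. Now $i_x$ is non-characteristic for $\mathcal H$, so $\mu(i_x^!\mathcal H)$ is the cohomology of this same $\muhom$ along $\{\varphi\}\times T_x^*\Sigma$ \cite[\S4.4, \S6.7]{KS}. By \eqref{eq:SS} it has finite support there. Hence the first arrow above is surjective.

Finally, transport around a loop $\gamma$ in $\Sigma'$ shows that $\gamma\cdot1\otimes u$ and $1\otimes\gamma^{-1}u$ have the same image under the second arrow. Since $\pi_1(\Sigma')$ surjects onto $\pi$, this gives \eqref{eq:image}.
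\end{proof}

\subsubsection{} Consider the commutative algebra $\mathcal A=\Sym(C\otimes\bC^n)$, with its action of $GL_n$. The map $e_x$ makes it an algebra over $\cO(\on{Mat})=\Sym(V^*\otimes\bC^n)$, where $\on{Mat}=\Hom(\bC^n,V)$ and representations of $\dG$ are placed at $x$. Let $\det$ denote the image of the determinant. Along a path this element is a map between constant sheaves, so it does not depend on $x$. Let $\mathcal A^{[d]}$ be the part of $\mathcal A$ that transforms under $GL_n$ like $\det^d$. It is a summand of a sum of copies of $C^{\otimes nd}$. Put
\[
\mathsf Z=\mathcal A[{\det}^{-1}]^{GL_n}=\on{colim}_d\,\mathcal A^{[d]}.
\]

\begin{prop}\label{p:proj}
If $\cF$ is finite, then $\mathsf Z\cF$ is finite and lies in $\cC$.
\end{prop}

\begin{proof}
Let $d>nd_0$, and let $Q$ be the cone of $\det\colon\mathcal A^{[d-1]}\to\mathcal A^{[d]}$. For any $x\neq y$, the $\cO(\on{Mat})$-module $\mathcal A$ has a filtration with pieces $\cO(\on{Mat})\otimes\Sym^j(C_x\otimes\bC^n)$. So $Q$ has a finite filtration by the $\det^d$-isotypic parts of
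\[
\cO(\on{Mat})/(\det)\otimes\Sym^j(C_x\otimes\bC^n).
\]
The Young diagrams in $\cO(\on{Mat})/(\det)$ have empty $n$-th row, so only the terms with $j\ge d$ contribute. Each of these is a sum of kernels having a factor $\Sym^{j'}C_x$ with $j'>d_0$.

Apply Lemma \ref{l:cyc}, choosing $x$ according to $\varphi$. It shows that $\Sing(\cF)\subset N_m$ implies $\Sing(Q\cF)\subset N_{m+1}$. So $Q^{\otimes(n+1)}$ kills finite sheaves. As $Q$ is dualizable, it is a retract of $Q^{\otimes(n+1)}\otimes(Q^\vee)^{\otimes n}$, so it also kills them. Therefore $\mathsf Z\cF=\mathcal A^{[d]}\cF$, which is finite.

On a disc in $\Sigma\setminus y$, the maps $e_x$ are adjoint to a map from the constant family $\bC^n\otimes\mathcal A$ to $H_V\otimes\mathcal A$. At each point it is pulled back from the tautological map on $\on{Mat}$. So it becomes an isomorphism when $\det$ is inverted. Since $\mathsf Z$ is a summand of $\mathcal A[\det^{-1}]$, the sheaf $H_V\mathsf Z\cF$ is constant along the disc. Now apply Lemma \ref{l:conv}.
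\end{proof}

\subsection{The finiteness theorem}
Let $f\in\cZ$ be such that all points of $R_f$ are smooth.

\begin{thm}\label{t:fin}
For compact $\cG,\cG'\in\cC$, the $\cZ_f$-module $H^*\Hom(\cG',\cG)[f^{-1}]$ is finitely generated.
\end{thm}

\begin{proof}
We may assume that $R_f$ is connected, that $\cG'=\delta_b$, and that $\cG=\mathsf P\cF$ with $\cF$ finite. The image of $\cZ_f[\pi]$ in $(\End V\otimes\cO(R_f))^{\dG}$ is a finite $\cZ_f$-module. Choose a projective birational map $Y\to\Spec\cZ_f$, with $Y$ smooth, on which this module becomes locally free modulo torsion. Call the resulting local system $\Theta$.

Let $R'\subset Y\times R_f$ be the strict transform of $R_f$. It is projective and birational over the smooth variety $R_f$. By resolving $R'$, we see that $\cO_{R_f}$ is an equivariant retract of the derived pushforward of $\cO_{R'}$. As $Y$ is proper over $\cZ_f$, it suffices to show that $\cO_{R'}*\cG$ has perfect stalks over each small affine open $\Spec S\subset Y$.

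On $\cC$ the kernel $C$ acts as the complex of chains on $\Sigma\setminus y$ with coefficients in $\Theta\otimes V^*_{\on{univ}}$. Over $R'$ the action of $S[\pi]$ on $V$ factors through $\Theta_{x_0}$. So each vector of $V$ extends to a flat map $\Theta\to V_{\on{univ}}$, which gives a retraction of $e_{x_0}$. We obtain algebra maps $\mathcal A\to\cO(\on{Mat})$ over $R'$, and then $\mathsf Z\to\cO_{R'}$. Hence $\cO_{R'}*\cG$ is a retract of $\cO_{R'}*\mathsf Z\cG$.

By Proposition \ref{p:proj}, $\mathsf Z\cG=\mathsf P\mathsf Z\cF=\mathsf Z\cF$ is finite. The sheaf $\cO_{R'}$ is perfect on $\LS\times\Spec S$, so it is built by cones and retracts from representations of $\dG$. These act by Hecke functors at $x_0$, which preserve finite sheaves.
\end{proof}

\begin{cor}\label{c:fin}
Let $\mathcal Q$ be a coherent sheaf on $R_f/\dG\times\Spec S$ on which $\cZ_f$ acts through a finite $S$-algebra. Then $\mathcal Q*\cG$ is finite over $S$ for every compact $\cG$.

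In particular, Hom complexes between compact objects are perfect over the locus of smooth irreducible points of $R$.
\end{cor}

\begin{proof}
The sheaf $\mathcal Q$ is perfect. By Theorem \ref{t:fin}, the stalks of $\mathcal Q*\cG$ have finitely generated cohomology over $\cZ_f\otimes S$, hence over $S$. For the second assertion, recall that $\dG/Z(\dG)$ acts properly on the irreducible locus. Apply the first assertion to the pushforward of $\cO$ along the graph of $\Spec S\to\LS$, one central character at a time.
\end{proof}

\part{}

\section{Constant Terms}

\subsection{Very unstable bundles}
Let $P$ be a standard parabolic subgroup with Levi subgroup $L$. An $L$-bundle is \emph{deep} if its Harder--Narasimhan type $\lambda$ has $\langle\alpha,\lambda\rangle$ large for each simple root $\alpha$ outside $L$. Here ``large'' is relative to $g$ and to the finitely many representations under discussion.

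We recall three facts from \cite{DG}. Over the deep locus, $\Bun_P\to\Bun_L$ is a gerbe for a unipotent group. Over the same locus, $\Bun_{P^-}\to\Bun_L$ is a bundle of affine spaces, which is contracted to $\Bun_L$ by a central cocharacter of $L$ and is smooth over $\Bun_G$. For $L=T$ and deep $\lambda$, the stack $\Bun_B^\lambda$ is the Harder--Narasimhan stratum $M_\lambda$, whose closure meets only strata of type $\ge\lambda$.

Let $J_L\cF$ denote the $*$-restriction of $\cF$ to the deep locus of $\Bun_L(\Sigma)$.

\begin{lem}\label{l:CT}
\begin{enumerate}
\item The functor $J_L$ preserves nilpotent singular support.
\item For $V\in\on{Rep}(\dG^I)$, write $V=\bigoplus V_\theta$ for the decomposition under the diagonal action of $Z(\check L)$. Then $J_LH_V\cF$ has a finite filtration whose pieces are shifts of the $H^L_{V_\theta}J_L\cF$. It is natural in $V$ and compatible with restriction to diagonals.
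\item For $\cF\in\cC$, the algebra $\cZ$ acts on $J_L\cF$ through the excursion operators of $L$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) This is a contraction argument, as in \cite[\S19]{AGKRRV} and \cite[\S5]{FK}. Pull $\cF$ back to $\Bun_{P^-}$, where it is $\bR_{>0}$-equivariant. Locally on $\Bun_L$, choose a proper homogeneous function $\rho\geq0$ on the fibers. Then $J_L\cF$ is the pushforward of $\cF|_{\rho\le1}$. Covectors in $\Sing(\cF)$ kill the Euler field, while $d\rho$ does not, so the boundary $\rho=1$ contributes nothing new. Thus any $\varphi\in\Sing(J_L\cF)$ pulls back to an element of $\Sing(\cF)$ at some point of the fiber. So $\varphi$ is the Levi part of a nilpotent Higgs field with values in $\mathfrak p^-$.

(2) Stratify the Hecke fiber by the components of the affine Grassmannian of $P$. On each piece the modified $P$-bundle is deep, so $p^*\cF$ is pulled back from the Grassmannian of $L$. The $!$-pushforward of $\cS_V$ from that piece is a shift of $\cS^L_{V_\theta}$, compatibly with fusion \cite{MV}.

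(3) By (1) the pieces in (2) are locally constant along $\Sigma^I$. So creation, monodromy and annihilation all preserve the filtration.
\end{proof}

\subsubsection{}\label{ss:eis} Holomorphic structures on a line bundle form an affine space. Hence $\Bun_T^\lambda(\Sigma)$ is aspherical with fundamental group $H^1(\Sigma,\Lambda\otimes\ori)$, which the Abel--Jacobi map identifies with $H_1(\Sigma,\Lambda)$ by Poincar\'e duality. So local systems on $M_\lambda$ are quasi-coherent sheaves on $R_T=\Hom(\pi,\dT)$, compatibly with Hecke functors. We write $J_\lambda\cF$ for the restriction of $\cF$ to $M_\lambda$.

Let $\cE^\lambda$ be the extension by zero of the universal local system on $M_\lambda$. By Lemma \ref{l:CT}(2), $H_V\cE^\lambda$ is filtered by shifts of the sheaves $V_\nu\otimes\cE^{\lambda-\nu}$. On the piece indexed by $\nu$, the monodromy along $\Sigma$ is $\nu$ applied to the universal point of $R_T$. So $\cE^\lambda\in\cC$ by Lemma \ref{l:conv}. It corepresents the costalk along $M_\lambda$, and is therefore compact. The algebra $\cZ$ acts on it through the restriction map $\cZ\to\cO(R_T)=\End(\cE^\lambda)$.

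\subsection{Eigensheaves at infinity}
Let $\cF$ be an eigensheaf with eigenvalue $\tau$. Let $\gamma_n$ be central cocharacters of $L$ with $\langle\alpha,\gamma_n\rangle\to\infty$ for the simple roots $\alpha$ outside $L$. Let $t_n$ be translation of $\Bun_L(\Sigma)$ by $\cO(\gamma_nx_0)$. Put
\[
\cF_L=\Big(\prod_nt_n^*J_L\cF\Big)\Big/\Big(\bigoplus_nt_n^*J_L\cF\Big).
\]
On each bounded open substack almost all terms are defined. So $\cF_L$ is a sheaf on the whole of $\Bun_L(\Sigma)$.

\subsubsection{}\label{ss:limit} Nilpotence and Hecke functors are compatible with products and sums. Lemma \ref{l:CT} therefore gives the following. The sheaf $\cF_L$ lies in $\cC(L)$. It is supported on the $\check L$-local systems that have the same semisimplification in $\dG$ as $\tau$. Finally,
\begin{equation}\label{eq:filt}
\cF_L\boxtimes V_\tau\ \text{ is filtered by shifts of the }H^L_{V_\theta}\cF_L .
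\end{equation}

If $\cF$ is not bounded, then $\cF_L\ne0$ for some proper $L$ and some $\gamma_n$. Indeed, take points with non-zero stalks whose types $\lambda_n$ have one degree and tend to infinity. Pass to a subsequence on which each $\langle\alpha,\lambda_n\rangle$ is constant or tends to infinity. The constant ones define $L$. After passing to a further subsequence, the points are central translates of points in a single stratum of $\Bun_L(\Sigma)$.

\begin{cor}\label{c:cusp}
An eigensheaf with irreducible eigenvalue is bounded. \qed
\end{cor}

\subsection{Types}
A \emph{generic abelian point} is the generic point $\chi$ of a component of $R_T$ that contains a central point of $R$. We also write $\chi$ for a $K$-point localized there. The elements $\chi(a_1)^\nu$, for $\nu\in\Lambda$, are distinct. We say that $\tau$ \emph{lies over} $\chi$ if its semisimplification is $\chi$. Such a $\tau$ is smooth, and we conjugate it so that $\tau(a_1)=\chi(a_1)$.

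\subsubsection{} Let $\check B$ be the Borel subgroup that preserves the order of the weights in Lemma \ref{l:CT}(2) for $L=T$. Call $\psi\in W\chi$ \emph{admissible} for $\tau$ if $\tau$ has a reduction to $\check B$ with torus part $\psi$. Admissible elements correspond to the Borel subgroups containing $\dT$ and the image of $\tau$. Let $n(\tau)$ be their number. They form a convex set of chambers, so any two are joined by simple reflections through admissible elements.

Let $\cF$ be an eigensheaf for $\tau$. By Lemma \ref{l:CT}(3), $J_\lambda\cF$ is supported on a subset of $W\chi$. Its elements are the \emph{types} of $\cF$. Take the $\psi$-part of the filtration on $J_\lambda\cF\boxtimes V_\tau$, and separate its pieces by the eigenvalues of $a_1$. This shows that the types do not depend on the deep coweight $\lambda$, and that they are admissible. In Part 3 we prove:
\begin{equation}\tag{$*_G$}
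\text{every admissible element is a type of every non-zero eigensheaf for }\tau .
\end{equation}
This is asserted for all $\tau$ over all generic abelian points, and for all choices in \S\ref{ss:satake}.

\begin{prop}\label{p:types}
Assume $(*_L)$ for all proper $L$. Let $\cF$ be an eigensheaf for $\tau$ that is not bounded. Then $\cF$ has a type. If $G$ has semisimple rank at least two, then $\cF$ has $n(\tau)$ types.
\end{prop}

\begin{proof}
For any $L$, the sheaf $\cF_L$ is the direct sum of parts $\cF_L^{o}$ indexed by the $W_L$-orbits $o\subset W\chi$. Let $\tau_L$ be a point at which $\cF_L^o$ has a non-zero fiber.

We claim that each type $\psi$ of this fiber is a type of $\cF$. The fiber is a colimit of Hecke translates of $\cF^o_L$. So for some $V$ and $\theta$, the sheaf $J_\lambda H^L_{V_\theta}\cF_L^o$ has a non-zero $\psi$-part. On the pieces of \eqref{eq:filt} for $\cF^o_L$, the element $a_1$ has disjoint sets of generalized eigenvalues, so the pieces cannot cancel. Hence $J_\lambda\cF_L$ has a non-zero $\psi$-part, and so does $J_{\lambda+\gamma_n}\cF$ for infinitely many $n$. With \S\ref{ss:limit} and $(*_L)$, the claim gives the first assertion.

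Now let $\psi$ be a type, and let $\alpha$ be a simple root such that $s_\alpha\psi$ is admissible. Let $L$ be the corresponding Levi subgroup of semisimple rank one, and put $o=\{\psi,s_\alpha\psi\}$. Then $\cF_L^o\ne0$. Choose $\tau_L$ as above. By \eqref{eq:filt}, $(V_\theta)_{\tau_L}$ is a subquotient of a multiple of $V_\tau$. As both $\psi$ and $s_\alpha\psi$ are admissible, $\tau$ is conjugate into the product of $\dT$ and the unipotent radical of $\check P$. So a subquotient with these constituents is semisimple. Thus $\tau_L$ is split. By $(*_L)$ and the claim, $s_\alpha\psi$ is a type of $\cF$.
\end{proof}

\section{Deforming Hecke Eigensheaves}

In this section we suppress Koszul signs.

\subsection{The Chern class and the Casimir tensor}
Fix a faithful representation of $G$. The relative determinant of a modification is a line bundle on the Hecke stack, once $\Sigma$ is locally oriented. Its Chern class gives natural maps $c_V\colon H_V\to H_V\otimes\ori[2]$.

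\begin{lem}\label{l:cas}
There is a non-degenerate invariant tensor $\Omega\in\dg\otimes\dg$ such that, under the symmetry $H_VH_{V'}\simeq H_{V'}H_V$ over $\Sigma^2$,
\[
c_V(H_{V'}\cF)-H_{V'}(c_V(\cF))=[\Delta]\cdot\Omega
\]
naturally in $\cF$. The right side means: restrict to the diagonal, apply $\Omega$ to $V\otimes V'$, and apply the Gysin map.
\end{lem}

\begin{proof}
The two terms on the left are induced by maps of degree two of the sheaf $\cS_{V\boxtimes V'}$, one for each order of convolution. The two line bundles are identified away from the diagonal. So the difference is a class supported on $\Delta$. As $\cS_{V\boxtimes V'}$ is locally acyclic over $\Sigma^2$, such a class is an endomorphism $\Omega_{V,V'}$ of $\cS_{V\otimes V'}$. It is natural in $V$ and $V'$.

To identify it we may replace $\Sigma$ by $\bC$ and work equivariantly for rotations, with parameter $\hbar$. Restricting to the origin gives
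\[
c_V*1-\beta^{-1}(1*c_V)\beta=\hbar\,\Omega_{V,V'}\quad\text{on }\cS_V*\cS_{V'},
\]
where $\beta$ is the commutativity constraint. Multiplication by $\hbar$ is injective on endomorphisms of degree zero, as one sees at fixed points of open orbits. The hexagon axiom shows that $\Omega_{V,V'}$ is a tensor derivation in $V'$. The class $c_{V\otimes V'}=c_V*1+1*c_{V'}$ commutes with $\beta$, so $\Omega_{V,V'}$ is symmetric. Hence it comes from an invariant element of $\dg\otimes\dg$.

Finally, take highest weights $\lambda,\mu$ and compare the rotation weights of the two line bundles at $z^{\lambda+\mu}$. Their difference is, up to sign, the trace form $(\lambda,\mu)$ of the chosen representation. This form is non-degenerate.
\end{proof}

\subsubsection{}\label{ss:D} Let $f\colon Y\to\LS$ be affine, and let $v\in H^j(Y\times\Sigma,\dg)$. For faithful $V$, the map $\End V\to\dg$ given by $u\mapsto\on{tr}_V(u\,\Omega)$ is a split surjection of representations. Lift $v$ along it to a class $u$. For $\cF\in\cC_Y$, consider the composite
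\[
f_*\cF\boxtimes\bC_\Sigma\xrightarrow{\on{coev}}\Delta^*H_{V^*}H_Vf_*\cF\xrightarrow{H_{V^*}(c_V)}\Delta^*H_{V^*}H_Vf_*\cF\otimes\ori[2]\xrightarrow{\on{ev}\circ u}f_*\cF\boxtimes\ori[2+j].
\]
Integrating over $\Sigma$ gives an endomorphism $D_v$ of degree $j$ of the functor $f_*$. Every arrow except the middle one commutes with Hecke functors. So Lemma \ref{l:cas} gives
\begin{equation}\label{eq:leib}
D_v(H_{V'}\cF)=H_{V'}(D_v(\cF))+v\quad\text{on }M\times\Sigma,
\end{equation}
where $v$ acts on $V'$. By adjunction, $D_v$ gives an endomorphism $d_v$ of $f^*$ satisfying the same rule.

\subsubsection{} A \emph{chart} is an \'etale map $f\colon Y\to\LS$ obtained by base change from an \'etale map of a smooth affine scheme $\Spec B$ to the rigidification of $\LS$ by $Z(\dG)$. Every smooth point whose stabilizer is finite modulo the center lies in a chart. Let $\cC_B$ be the part of $\cC_Y$ of degree zero. It is $B$-linear, and its fibers are the categories $\cC_\sigma$.

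The identity is a direct summand of $f^*f_*$. So Hom complexes in $\cC_B$ are summands of the Hom complexes of the underlying sheaves, and \S\ref{ss:sheaves} applies to them. For the same reason $f^*D_v$ induces a class $\partial_v\in HH^j(\cC_Y)$, which again satisfies \eqref{eq:leib}. A vector field on $\Spec B$ lifts to a class $v$ with $j=1$.

\subsubsection{} Let $Y$ be $\LS$ or a chart, and let $y\in Y(K)$ be a smooth point. The loop group of $Y$ at $y$ has Lie algebra $R\Gamma(\Sigma,\dg_y)$ and acts on the fiber functor of $\QCoh(Y)$. Write $\on{at}_v$ for the action of $v\in H^j(\Sigma,\dg_y)$.

\begin{lem}\label{l:leib}
Let $d$ be an endomorphism of $y^*\colon\cC_Y\to\cC_y$ that satisfies \eqref{eq:leib}. Then
\[
d(\kappa*\cG)=1\otimes d(\cG)+\on{at}_v(\kappa)\otimes1\quad\text{on }\kappa_y\otimes\cG_y
\]
for $\kappa=y_*K$. The same holds for any $\kappa$ with a map to $y_*K$ that is injective on the cohomology of the fibers at $y$.
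\end{lem}

\begin{proof}
Both sides are natural in $\kappa$. By \eqref{eq:leib} they agree on the complexes $\kappa_V=C_*(\Sigma,V_{\on{univ}}\otimes V_y^*)$, and by iteration on their tensor products. The trace gives maps from the $\kappa_V$ to the algebra $y_*K$. It suffices to see that their images generate
\[
H^*(y^*y_*K)=\cO(\on{Aut}y)\otimes\textstyle\bigwedge H^1(\Sigma,\dg_y)^*.
\]
In degree $0$ we obtain all matrix coefficients. In degree $-1$, at $\gamma\in\on{Aut}y$, the map is dual to $H^1(\Sigma,\dg_y)\to H^1(\Sigma,\End V_y)$, $u\mapsto u\gamma$. This is injective when $V$ is faithful.
\end{proof}

\begin{cor}\label{c:wt}
Let $\sigma$ be a smooth point, $T'\subset\on{Aut}\sigma$ a diagonalizable subgroup, and $\mu$ a cocharacter of $T'$. There are $T'$-invariant endomorphisms $d_\mu$ of the objects $\cG_\sigma$, for $\cG\in\cC$, such that
\[
d_\mu\phi-\phi\, d_\mu=\langle\mu,\nu\rangle\phi
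\]
for every $\phi\in H^*\Hom(\cG_\sigma,\cG'_\sigma)$ of weight $\nu$. So if the weight spaces of these Hom complexes are finite-dimensional for all compact $\cG,\cG'$, then the complexes themselves are.
\end{cor}

\begin{proof}
Let $v\in H^0(\Sigma,\dg_\sigma)$ be the derivative of $\mu$. View $\phi$ as a map $\cG\to\sigma_*K*\cG'$. Naturality of $d_v$ and Lemma \ref{l:leib} give the relation, up to a sign. The invariant component of $d_v$ satisfies it as well. For compact objects this component lies in a finite-dimensional algebra, so it has finitely many eigenvalues. Hence only finitely many weights occur.
\end{proof}

\subsection{Flows}
Fix a chart, a vector field $v$ on $\Spec B$, and a $K$-point $y$. Let $y_s$ be the flow line through $y$, viewed as a $K[[s]]$-point.

\begin{prop}\label{p:flow}
The category of finite objects of $\cC_B\otimes K[[s]]$ has a $K[[s]]$-linear autoequivalence $\Phi$, equal to the identity modulo $s$, with the following property. For bounded $\cF$, the object $\cF[s^{-1}]$ is supported at $y$ if and only if $\Phi(\cF)[s^{-1}]$ is supported at $y_s$.
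\end{prop}

\begin{proof}
Finite objects are the $A_\infty$-modules over the dg category of compact generators that take values in finite free $K[[s]]$-complexes. Represent $\partial_v$ by a normalized Hochschild cocycle, that is, by a coderivation of the bar construction. Let $\Phi$ be pullback along $\exp(s\partial_v)$. It preserves boundedness, by Nakayama's lemma.

Write $\partial$ for the derivation $\{\partial_v,-\}$ of the commutative ring $HH^0(\cC_B)$. An element $u$ of this ring acts on $\Phi(\cF)$ as $\exp(s\partial)u$ acts on $\cF$.

Let $\epsilon$ be a character of $HH^0(\cC_B)$ that occurs on a finite bounded object $\cF$ over a field. Its restriction to $B$ is a point $y'$. We claim that
\begin{equation}\label{eq:br}
\epsilon(\partial z)=\epsilon(vz)\quad\text{for }z\in B.
\end{equation}
We may take $z$ to be a coordinate vanishing at $y'$. Let $\kappa$ be the cone of $z$, with boundary map $\beta\colon\kappa\to\kappa[1]$. By the definition of the bracket, $\partial_v(\kappa*\cF)-\kappa*\partial_v(\cF)=(\partial z)\beta$. On the fiber at $y'$ we have $\on{at}_v(\kappa)=(vz)\beta$. By Lemma \ref{l:leib}, $\partial z-vz$ acts by zero on $\cF_{y'}$. This proves \eqref{eq:br}.

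The character $\epsilon\circ\exp(s\partial)$ occurs on $\Phi(\cF[[s]])[s^{-1}]$. That object is finite and bounded, and its endomorphisms are those of $\cF$ with scalars extended. Applying \eqref{eq:br} to it shows that the restriction of $\epsilon\circ\exp(s\partial)$ to $B$ solves the flow equation. So $\epsilon(\partial^nz)=\epsilon(v^nz)$ for all $n$. Apply this to the characters occurring on $\cF[s^{-1}]$ and on $\Phi(\cF)[s^{-1}]$, for any bounded $\cF$ over $K[[s]]$. The assertion about supports follows.
\end{proof}

\begin{cor}\label{c:const}
Let $R^\circ$ be a connected component of the smooth locus of $R$. If $\cC_\sigma\simeq\Vect$ at its geometric generic point, then the same holds at each irreducible geometric point of $R^\circ$.
\end{cor}

\begin{proof}
Let $y$ be such a point, in a chart with \'etale coordinates $z_1,\dots,z_m$. Some compact $\cG$ has a non-zero generic fiber. Its endomorphism complex is perfect by Corollary \ref{c:fin}, so $\cC_y\neq0$. The objects $\cG_y$ are finite and bounded by Corollaries \ref{c:fin} and \ref{c:cusp}. They are compact generators of the subcategory $\cC_{[y]}\subset\cC_B$ of objects supported at $y$.

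Flow along each $\partial/\partial z_i$ in turn. We reach a point $y'$ over the generic point. After extending scalars, the compact objects of $\cC_{[y]}$ embed fully faithfully into $\cC_{[y']}$. By \S\ref{ss:lin}, the latter is the category of torsion modules over a power series ring $\widehat B$ in $m$ variables. The objects in the image are finite and have finite-dimensional endomorphisms, so they are complexes of finite length. Any non-zero such complex generates. Hence $\cC_{[y]}$ is also the category of torsion $\widehat B$-modules.

Restriction of Hochschild cochains to $\cC_{[y]}$ sends the $z_j$ to elements of $\widehat B$. It sends the classes $\partial_{\partial/\partial z_i}$ to derivations $\partial_i$ of $\widehat B$. By \eqref{eq:br}, $\partial_iz_j=\delta_{ij}$ at the closed point. So the $z_j$ are coordinates on $\widehat B$, and the fiber $\cC_y$ is the category of modules over $\widehat B\otimes_BK=K$. Finally, a finite-dimensional dg algebra over an algebraically closed field is Morita trivial if it becomes so over an extension.
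\end{proof}

\subsection{Monodromy of semiorthogonal decompositions}
Let $U$ be the coarse space of the irreducible points of $R^\circ$ with stabilizer $Z(\dG)$. Its affine open subsets are charts. For $y\in U(K)$, let $\cN_y$ be the category of compact objects of $\cC\otimes K$ of degree zero that are supported at $y$.

The category $\cN_y$ has finite-dimensional Hom complexes. It also has a single generator. Indeed, Corollary \ref{c:cusp} applied to the sum of all the $\cG_y$ shows that finitely many stalks detect the objects of $\cC_y$.

\begin{lem}\label{l:cpt}
Let $\cF\to\cF'$ be a map of finite bounded objects of $\cC\otimes K$ of degree zero. Suppose that $\End(\cF')$ is finite-dimensional and that $\End(\cF)\to\Hom(\cF,\cF')$ is an isomorphism. Then $\cF$ is compact.
\end{lem}

\begin{proof}
Let $u$ be a $GL_N(\bC)$-torsor over a bounded open substack supporting both objects, whose total space is a semi-algebraic manifold. Its Chern classes act nilpotently on $\cF'$, hence on $\cF$. So $\cF$ lies in the thick subcategory generated by its Koszul complex on these classes, which is a shift of $u_!u^*\cF$. Maps out of that object are computed on the total space, so they commute with colimits in $\cC$.
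\end{proof}

\begin{prop}\label{p:sod}
Let $\eta$ be the generic point of $U$. A semiorthogonal decomposition of $\cN_\eta\otimes K$, with $K$ algebraically closed, is defined over a finite extension of $\bC(U)$. Its field of definition is unramified over $U$.
\end{prop}

\begin{proof}
Semiorthogonal decompositions are rigid; compare \cite{KO}. Indeed, consider a proper category with a generator over an algebraically closed field, and a decomposition defined over an extension. Spread out the decomposition triangle $\cG'\to\cG\to\cG''$ of the generator over a variety. The perfect complex $\Hom(\cG'_a,\cG''_b)$ vanishes on the diagonal $a=b$, hence near it. So the generic decomposition agrees with the one at some closed point. This gives the first assertion.

Let $y$ be the generic point of a divisor in $U$, with residue field $K_0$, and let $v$ be transverse to the divisor. Then $y_s$ identifies the completed local ring at $y$ with $K_0[[s]]$. By Lemma \ref{l:cpt}, the objects $\Phi(\cG_y[[s]])[s^{-1}]$ and $\Phi^{-1}(\cG_{y_s})[s^{-1}]$ are compact. So $\Phi$ gives an equivalence $\cN_y\otimes K_0((s))\simeq\cN_\eta\otimes K_0((s))$. By rigidity, any decomposition over the algebraic closure of $K_0((s))$ comes from one of $\cN_y\otimes\overline{K_0}$. It is therefore fixed by inertia. Purity of the branch locus finishes the proof.
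\end{proof}

\part{}

\section{The Automorphic Category Near an Abelian Point}

Throughout this section $G$ is not a torus, and we assume $(*_L)$ for all proper $L$. Fix a generic abelian point $\chi$, with residue field $\bF$.

\subsection{The local model}
Let $R'\subset R$ be the locus where $a_1$ is a strongly regular element of $\dT$. Put $\cZ'=\cO(R')^{\dT}$. The map $\cZ\to\cZ'$ is \'etale, and $R'/\dT\to\LS$ is its base change. Let $(A_0,\fm_0)$ be the completed local ring of $\cZ'$ at $\chi$, with a chosen coefficient field $\bF$. Put $A=\cO(R')\otimes_{\cZ'}A_0$.

The ring $A$ is graded by $\Lambda$. Its maximal graded ideal $\fm$ is generated by a regular sequence of homogeneous elements $x_i$. Their weights are the roots of $\dG$, each occurring $k-2$ times. Each $A_\nu$ is finite over $A_0$, and $A$ is $\fm$-adically complete as a graded ring. Completeness is always meant in the graded sense.

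\subsubsection{} The points over $\chi$ are, up to conjugacy, the points of the \emph{null cone} $\Spec A/\fm_0A$. For a Weyl chamber $w$, let $\cO_w$ be the quotient of $A$ by the $x_i$ of $w$-positive weight, and put $V_w=\Spec\cO_w$. The null cone is the union of the $V_w$, and a point $\tau$ lies in exactly $n(\tau)$ of them. Call $\tau$ \emph{degenerate} if its stabilizer in $\dT/Z(\dG)$ is infinite.

\subsubsection{} Put $\cC'=\cC\otimes_\cZ A_0$. Graded $A$-modules act on $\cC'$. Write $\cG(\nu)$ for the twist by $\nu$, and put $\uHom(\cG,\cG')=\bigoplus_\nu\Hom(\cG,\cG'(\nu))$. We have $H_{V,x_0}\cG=\bigoplus V_\nu\otimes\cG(\nu)$. By Theorem \ref{t:fin}, for compact objects each weight space of $\uHom$ has finitely generated cohomology over $A_0$.

\subsubsection{}\label{ss:Ew} The image of $\cE^\lambda$ in $\cC'$ is a sum of $|W|$ compact objects, one for each element of $W\chi$. Each has endomorphism ring $\bF$. Compare the eigenvalues of $a_1$ in the two descriptions of $H_{V,x_0}\cE^\lambda$, here and in \S\ref{ss:eis}. We find that the summands can be labeled $\cE_w$ by the Weyl chambers in such a way that, for $\nu$ in the chamber $w$, the twist $\cE_w(\nu)$ is a shift of the corresponding summand of $\cE^{\lambda+w^{-1}\nu}$.

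By the closure relations between strata, $\uHom(\cE_w,\cE_w)$ is $\bF$ in weight zero, and its other weights are sums of $w$-negative roots. It follows that $\uHom(\cE_w,\cE_w)$ is complete. Indeed, the $x_i$ of positive weight act by zero on its cohomology, and division by the others leads out of the set of weights.

\subsubsection{}\label{ss:deep} A compact object of $\cC'$ has zero stalks on all sufficiently deep strata $M_\lambda$. Indeed, the stalk of $\delta_b$ on $M_\lambda$ is dual, up to shift, to $\Hom(\delta_b,\bD\cE^\lambda)$. This vanishes unless $b$ is in the closure of $M_\lambda$.

\subsection{The fiber at $\chi$}

\begin{prop}\label{p:anchor}
The fiber $(\cE_w)_\chi$ is a non-zero finite sum of shifts and twists of one graded exceptional object.
\end{prop}

\begin{proof}
Write $\cE=\cE_w$. The fiber is non-zero by completeness. We work in the graded fiber category $\cC'\otimes_A\bF$.

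\step1 By Corollary \ref{c:wt}, $\End(\cE_\chi)$ is finite-dimensional. Decompose $\cE_\chi$ into graded indecomposable objects. On each summand $\cF$, the minimal polynomial of $d_\mu$ is a power of an irreducible polynomial. Let $c_\mu(\cF)$ be the mean of its roots. A non-zero map of weight $\nu$ from $\cF$ to $\cF'$ forces $c_\mu(\cF')-c_\mu(\cF)=\langle\mu,\nu\rangle$ for all $\mu$. So we can twist the summands so that all maps between them have weight zero. The same then holds in the thick subcategory $\mathcal P$ that they generate.

Let $\cF,\cF'\in\mathcal P$, and regard them as objects of $\cC'$. The Koszul resolution of $\bF$ gives $\Hom_{\cC'}(\cF,\cF'(\nu))$ a natural filtration with pieces
\[
\Hom_{\mathcal P}(\cF,\cF')\otimes\big(\textstyle\bigwedge^j(\fm/\fm^2)^*\big)_\nu[-j].
\]
Order $\Lambda$ totally, by a generic linear form that is positive on the $w$-positive roots. The largest weight $\nu_0$ of the exterior algebra has multiplicity one. So this Hom complex vanishes for $\nu>\nu_0$, and for $\nu=\nu_0$ it is a fixed shift of $\Hom_{\mathcal P}(\cF,\cF')$.

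\step2 We compute the same complex in a second way. The twists $\cE(\nu)$ form an exceptional collection in $\cC'$, and each $\cF\in\mathcal P$ is built from finitely many of them. Let $\cF^\nu$ be the multiplicity complex of $\cE(\nu)$; it is an exact functor of $\cF$. For $\cF\ne0$, let $a(\cF)$ and $b(\cF)$ be the largest and the smallest $\nu$ with $\cF^\nu\neq0$. By semiorthogonality,
\begin{equation}\label{eq:top}
\begin{gathered}
\text{the largest weight of }\uHom(\cF,\cF')\text{ is }a(\cF)-b(\cF'),\\
\text{and its weight space is }(\cF^{a(\cF)})^*\otimes\cF'^{\,b(\cF')}.
\end{gathered}
\end{equation}

\step3 Comparing the two steps gives $a(\cF)-b(\cF')=\nu_0$ for all non-zero $\cF,\cF'\in\mathcal P$. So $a$ and $b$ are constant on $\mathcal P$. Up to a fixed shift, and naturally in both variables,
\[
\Hom_{\mathcal P}(\cF,\cF')\simeq(\cF^a)^*\otimes\cF'^{\,b}.
\]
Thus $\cF'\mapsto\cF'^{\,b}$ is a summand of a corepresentable functor. It is corepresented by some $\cF_1$, and Yoneda's lemma gives $\cF\simeq\cF^a\otimes\cF_1$ for all $\cF$. In particular $\dim\cF_1^a=1$. Dually, every object is a sum of shifts of some $\cF_2$ with $\dim\cF_2^b=1$. Hence $\cF_1$ is a shift of $\cF_2$, and it is exceptional.
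\end{proof}

\begin{lem}\label{l:gen}
Let $\tau\in V_w$ be degenerate. Suppose that:
\begin{enumerate}
\item Hom complexes between compact objects of $\cC_\tau$ are finite-dimensional;
\item $(\cE_w)_\tau$ is a non-zero finite sum of shifts of an exceptional object;
\item $(\cE_{w'})_\tau=0$ whenever $\tau\notin V_{w'}$.
\end{enumerate}
Then $(\cE_w)_\tau$ generates $\cC_\tau$.
\end{lem}

\begin{proof}
Let $\cG$ be compact, and let $\cF$ be the projection of $\cG_\tau$ to the right orthogonal of $(\cE_w)_\tau$. It is compact by (1) and (2), and therefore finite. Suppose $\cF\neq0$.

The object $\cF$ is equivariant for the stabilizer of $\tau$. So in each degree its underlying sheaf is a sum of infinitely many non-zero isotypic parts. Since its stalks are finite-dimensional, almost all of these parts vanish on any given bounded open substack. Hence neither $\cF$ nor $\bD\cF$ is bounded.

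If the semisimple rank is at least two, then $\bD\cF$ has $n(\tau)$ types, by \S\ref{ss:dual} and Proposition \ref{p:types}. So $\Hom((\cE_{w'})_\tau,\cF)\ne0$ for $n(\tau)$ chambers $w'$. By (3) these include $w$, a contradiction.

In semisimple rank one we have $\tau=\chi$. Let $w'$ be the other chamber. The costalk of the isotypic part $\cF(\nu)$ on a deep stratum is $\Hom(\cE_{w'}(\nu'),\cF(\nu))$, where $\nu'$ runs over a half-line in the direction of $w'$. By (1) this vanishes unless $\nu-\nu'$ is in a fixed finite set. So for $\nu$ in the root lattice, far in the direction of $w$, the sheaf $\cF(\nu)$ has no deep costalks. The remaining strata form a bounded open substack, on which it also vanishes. Thus $\cF(\nu)=0$, a contradiction.
\end{proof}

\subsubsection{}\label{ss:W} Lemma \ref{l:gen} applies to $\tau=\chi$. So $\cC_\chi\simeq\Vect$.

Lift the graded exceptional generator over each $A/\fm^n$, and let $\cW\in\cC'$ be the limit. It is complete, and $\uHom(\cW,\cW)=A$. For compact $\cG$, the module $\uHom(\cG,\cW)$ is complete with finite-dimensional fiber, so it is perfect. Let $\Pi(\cG)$ be its dual. Define $\cX(\cG)$ by the triangle
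\begin{equation}\label{eq:tri}
\cX(\cG)\to\cG\to\Pi(\cG)\otimes_A\cW .
\end{equation}
The second map is an isomorphism on the fiber at $\chi$, and its target is complete. So $\uHom_A(\Pi\cG',\Pi\cG)$ is the completion of $\uHom(\cG',\cG)$. Our goal is to show that $\cX$ vanishes.

\begin{lem}\label{l:Ow}
Up to shift and twist, $\Pi(\cE_w)\simeq\cO_w$.
\end{lem}

\begin{proof}
By \S\ref{ss:Ew}, $\Pi(\cE_w)$ has the same graded endomorphisms as $\cE_w$. The $x_i$ of positive weight act on it by zero, so it is built from twists of $\cO_w$. These twists form an exceptional collection, because $\uHom_A(\cO_w,\cO_w)$ is $\bF$ in weight zero and its other weights are negative. If two different twists occurred, then \eqref{eq:top} would give an endomorphism of positive weight. So only one occurs, and it has multiplicity one since $\End(\cE_w)=\bF$.
\end{proof}

\subsection{The null cone}

\begin{prop}\label{p:deg}
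If $\tau$ is degenerate, then $\cX(\cG)_\tau=0$ for all compact $\cG$.
\end{prop}

\begin{proof}
We use induction on the dimension of the orbit $O=\dT\tau$. The points of $\overline O\setminus O$ are degenerate. So by induction $\cX(\cG)\otimes\cO(\overline O)=\cX(\cG)\otimes\cO(O)$. The left side is finite, because $\cO(\overline O)$ is built from finitely many twists of some $\cO_w\otimes_\bF K$. By \eqref{eq:tri}, Hom complexes between compact objects of $\cC_\tau$ have finite-dimensional weight spaces for the stabilizer of $\tau$.

Corollary \ref{c:wt} now gives hypothesis (1) of Lemma \ref{l:gen}, and Lemma \ref{l:Ow} gives (2) and (3). So $(\cE_w)_\tau$ generates $\cC_\tau$. The fiber of $\Pi$ at $\tau$ is fully faithful on this generator, hence on all compact objects. This says that $\cX(\cG)_\tau=0$.
\end{proof}

The next proof is an instance of the game of polytopes of \cite[\S5]{FK}, played with Koszul complexes.

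\begin{prop}\label{p:W}
We have $\cX(\cE_w)=0$. Moreover, for some compact $\cG$ the complex $\Pi(\cG)$ is supported on all of $\Spec A$.
\end{prop}

\begin{proof}
\step1 Put $N=\uHom(\delta_b,\cX(\cE_w))$. It is $\fm_0$-torsion, and its weights lie in one coset of the root lattice. Let $\nu$ be far inside the chamber $w$. Then $\cE_w(\nu)$ has zero stalk at $b$, and $\Pi(\delta_b)^\vee\otimes\cO_w$ vanishes in weight $\nu$. So $N_\nu=0$.

Let $\ell$ be a non-zero linear form on the real span of the roots. The Koszul complex on the $x_i$ whose weights are not killed by $\ell$ meets the null cone only in degenerate points. By Proposition \ref{p:deg} its tensor product with $N$ is zero. It has exactly one term at each extreme value of $\ell$. So there is a finite set $P_\ell$, on which $\ell<0$, such that $N_\nu=0$ whenever $N$ vanishes on $\nu+P_\ell$.

Only finitely many sets $P_\ell$ occur. By compactness, there is an $\varepsilon>0$ such that every linear form of norm one is at most $-\varepsilon$ on one of them. Suppose $N\ne0$. Choose a point $\nu_1$ very far from the weights of $N$, and let $\nu$ be a nearest weight. Take the linear form in the direction of $\nu-\nu_1$, and a set $P$ on which it is at most $-\varepsilon$. All points of $\nu+P$ are closer to $\nu_1$ than $\nu$ is. So $N_\nu=0$, a contradiction. Hence $\cX(\cE_w)=0$.

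\step2 We now know that $\cO_w\otimes\cW$ is $\cE_w$, up to shift and twist. Its twists are summands of Hecke translates of $\cE_w$, so they are bounded. A finitely generated graded module supported on the null cone is built from twists of the $\cO_w$. So the Koszul complex of $\cW$ on generators of $\fm_0$ is bounded. The stalks of $\cW$ are finite over $A_0$, so $\cW$ is bounded by Nakayama's lemma.

Suppose that no $\Pi(\cG)$ has full support. Generic orbits in $\Spec A$ are closed, so all stalks of $\cW$ are torsion over $A_0$. There are finitely many strata to consider, so some non-zero element of $A_0$ acts nilpotently on the underlying sheaf of $\cW$. The forgetful functor $\cC'\to\cC$ is faithful on complete objects, because $\cZ\to\cZ'$ is \'etale. This contradicts $\End(\cW)=A_0$.
\end{proof}

\begin{cor}\label{c:orth}
Let $\tau$ be a non-degenerate $K$-point of the null cone, with orbit $O$. Then $\cX(\cG)\otimes\cO(O)$ is finite and bounded. Moreover,
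\[
\Hom_{\cC\otimes K}(\cX(\cG)\otimes\cO(O),\,N\otimes\cW)=0
\]
for every finitely generated graded module $N$ over $A\otimes_\bF K$ that is killed by a power of $\fm_0$.
\end{cor}

\begin{proof}
By Proposition \ref{p:deg} the object equals $\cX(\cG)\otimes\cO(\overline O)$, so it is finite. By \S\ref{ss:deep} and Step 2 above, it has zero stalks on very deep strata. It is one degree of the eigensheaf $\cX(\cG)_\tau$, which therefore has no type. By Proposition \ref{p:types} it is bounded.

For the second assertion we may replace $N\otimes\cW$ by $\cE_w(\nu)\otimes_\bF K$. Both objects are supported at the same $K$-point of $\Spec\cZ'$. So the Hom complex can be computed over $\cZ'$, where twisting is an autoequivalence. The source is invariant under twisting by a sublattice of finite index in the root lattice. We may therefore take $\nu$ far inside the chamber $w$. The target then vanishes on a bounded open substack from which the source is extended by zero.
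\end{proof}

\section{Existence and Uniqueness of Eigensheaves}

\subsection{The induction}

\begin{thm}\label{t:main}
Let $G$ be split reductive with simply connected derived group. Let $R^\circ$ be a component of the smooth locus of $R$ that contains a central point $\zeta$. Then $\cC_\sigma\simeq\Vect$ for every irreducible geometric point $\sigma$ of $R^\circ$. Moreover, $(*_G)$ holds.
\end{thm}

\begin{proof}
For a torus both assertions follow from \S\ref{ss:eis}. Otherwise we assume $(*_L)$ for all proper $L$. Let $\chi$ be the generic point of the component of $R_T$ through $\zeta$. We use the notation of the previous section.

\step1 \emph{A symmetric arc.} Write $a_i=\zeta(a_i)\exp(u_i)$. Then $u_1,\dots,u_{k-1}\in\dg$ are $\dG$-equivariant coordinates on the completed local ring $\widehat\cO$ of $R$ at $\zeta$. Put
\[
u_1=h_1,\qquad u_i=h_i+t\sum_\alpha y_{i\alpha}e_\alpha\quad(2\le i\le k-1).
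\]
Here the $h_i\in\check{\mathfrak t}$ and the $y_{i\alpha}$ are variables, and the $e_\alpha$ are root vectors. Let $K_0=\on{Frac}(\bC[[h]])(y)$ and $K=K_0((t))$. We obtain a point $\sigma\in R'(K_0[[t]])$. It reduces to $\chi$, and over $K$ it lies over the generic point of $U$. The normalizer $N(\dT)$ acts on $K$, and $\sigma$ is equivariant.

The closure of the $\dT$-orbit of $\sigma$ is the spectrum of the graded $A$-algebra
\[
A_\sigma=K_0[[t]]\,[\,te^\alpha:\alpha\text{ a root}\,]\subset K[\Lambda].
\]
This is the toric degeneration defined by the convex hull of the roots. The open orbits of its special fiber correspond to the facets $F$ of that polytope. All other orbits consist of degenerate points.

\step2 \emph{Decomposition by facets.} Let $\cG\in\cC$ be compact of degree zero. By Corollary \ref{c:fin} and \eqref{eq:tri}, the sheaf $\cX(\cG)\otimes_AA_\sigma$ is finite over $K_0[[t]]$. In particular it is $t$-adically complete. By Proposition \ref{p:deg}, its reduction modulo $t^n$ is the sum of its localizations to the open orbits. Passing to the limit, we get
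\[
\cX(\cG)\otimes_AA_\sigma=\bigoplus_F\cX_F(\cG).
\]
Each $\cX_F(\cG)$ is bounded, by Corollary \ref{c:orth} and Nakayama's lemma.

Modulo $t$, there are no maps from $\cX_F(\cG)$ to $\Pi(\cG')\otimes\cW\otimes A_\sigma$, again by Corollary \ref{c:orth}. There are also none to $\cX_{F'}(\cG')$ for $F'\ne F$, since some homogeneous function is invertible on the source and nilpotent on the target. By \S\ref{ss:sheaves} and Nakayama's lemma, these Hom complexes vanish over $K_0[[t]]$, and hence over $K$.

Now invert $t$. The object $\cG\otimes_AA_\sigma$ becomes $\cG_\sigma\in\cN_\sigma$. We have shown that $\cX_F(\cG)[t^{-1}]$ has no maps to the cone of $\cX_F(\cG')[t^{-1}]\to\cG'_\sigma$, for any $\cG$ and $\cG'$. By Lemma \ref{l:cpt} the objects $\cX_F(\cG)[t^{-1}]$ are compact. So they generate a semiorthogonal component $\cN_F$ of $\cN_\sigma$. The components $\cN_F$ are mutually orthogonal. By construction, an element $\dot w\in N(\dT)$, acting through its automorphism of $K$ over $\bC(U)$, takes $\cN_F$ to $\cN_{wF}$.

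\step3 \emph{Monodromy.} By Proposition \ref{p:sod}, the field of definition $K_F\subset K$ of $\cN_F$ is the function field of a finite \'etale cover of $U$.

A point of $R^\circ$ that does not lie over $U$ takes values in a proper parabolic subgroup, or in the centralizer of a non-central semisimple element. There are finitely many conjugacy classes of such subgroups $\check H$. For each, the locus $\dG\cdot\check H^{k-1}$ has codimension at least $(k-2)\on{codim}\check H\ge2$ in $\dG^{k-1}$. So the cover pulls back to an \'etale cover of the complement of a subset of codimension at least two in $\Spec\widehat\cO$. By purity it is trivial there.

The group $\dG(\bC)$ permutes the finitely many sections of this trivial cover. It has no non-trivial finite quotient, so it fixes each of them. The inclusion $K_F\subset K$ is the restriction of one section. Hence $N(\dT)$ fixes $K_F$ pointwise, and $\cN_F=\cN_{wF}$ for all $w\in W$.

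No facet is fixed by all of $W$, because its barycenter is a non-zero vector in the span of the roots. So $\cN_F$ is orthogonal to itself, and is zero. Thus $\cX(\cG)_\sigma=0$ for all $\cG$. By \eqref{eq:tri} the functor $\Pi$ is fully faithful on the compact objects of $\cC_\sigma$, and by Proposition \ref{p:W} it is non-zero. Hence $\cC_\sigma\simeq\Vect$. Corollary \ref{c:const} now gives the first assertion of the theorem.

\step4 \emph{The remaining points of the null cone.} Suppose that $\cX(\cG)_\tau\ne0$ for some point $\tau$ of the null cone. By Proposition \ref{p:deg}, $\tau$ is non-degenerate. So it is the image of a point $y$ of a chart over $R'/\dT$. By Corollary \ref{c:orth}, $\cX(\cG)_\tau$ gives a non-zero finite bounded object $\cF\in\cC_B$ supported at $y$. We have $\Hom(\cF,\cW_\tau)=0$, by that corollary and \S\ref{ss:sheaves}. Indeed, $\cW\otimes\cO(O)$ is a filtered colimit of twists of $\cW\otimes\cO(\overline O)$, of locally uniform amplitude.

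Choose a vector field whose value at $y$ is outside the tangent cone of the reducible locus. Then the generic point of $y_s$ is irreducible. The arc $y_s$ lifts to $\Spec A$, so it defines a finite object $\cW_{y_s}$ over $K[[s]]$. By Nakayama's lemma, $\Hom(\Phi(\cF[[s]]),\cW_{y_s})=0$. This remains true after inverting $s$.

After inverting $s$, both objects are supported at $y_s$, by Proposition \ref{p:flow}. The first is non-zero because its endomorphisms are those of $\cF$, with scalars extended. The second is non-zero by Proposition \ref{p:W}. By Step 3 they are complexes of finite length over a power series ring. Two such non-zero complexes are never orthogonal. This contradiction shows that $\cX(\cG)_\tau=0$ on the whole null cone.

\step5 It follows that $\cC_\tau\simeq\Vect$ for every $\tau$ over $\chi$. By Lemma \ref{l:Ow}, $(\cE_w)_\tau$ is a generator whenever $\tau\in V_w$. So the deep costalks of a non-zero eigensheaf for $\tau$ are supported on $n(\tau)$ points of $R_T$. This holds for every $\zeta$. Applying it to the Verdier dual, by \S\ref{ss:dual}, we find that a non-zero eigensheaf for $\tau$ has $n(\tau)$ types. This is $(*_G)$.
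\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:A}]
If $\sigma$ is irreducible on $X(\bC)$, then $H^0(X(\bC),\dg_\sigma)=0$. So $\sigma$ is smooth and irreducible.

Let $\widetilde G$ be the simply connected cover of $\dG$. By the Frobenius--Schur formula, $|\Hom(\pi,\widetilde G(\bF_q))|$ equals $|\widetilde G(\bF_q)|^{k-1}\sum_\rho\iota(\rho)^k(\dim\rho)^{2-k}$. Here $\rho$ runs over the irreducible representations and $\iota(\rho)\in\{0,\pm1\}$. By \cite{LSh}, $\sum_\rho(\dim\rho)^{-2}\to1$ as $q\to\infty$. Every component of $\Hom(\pi,\widetilde G)$ has dimension at least $(k-1)\dim\widetilde G$. So the Lang--Weil estimates show that this variety is irreducible. Hence all liftable smooth points lie in the component $R^\circ$ of the trivial local system.

Theorem \ref{t:main} now gives $\cC_\sigma\simeq\Vect$. The generator is compact, so it is constructible by Corollary \ref{c:fin}. It and its Verdier dual are bounded, by Corollary \ref{c:cusp}.

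Finally, choose a compact $\cG$ with non-zero fiber at the generic point of $\LS^\circ$. By Corollary \ref{c:fin}, its internal endomorphism algebra is a perfect complex on $\LS^\circ$. It therefore has full support, so $\cG$ generates every fiber $\cC_\sigma$. Hence the restriction of $\cC$ to $\LS^\circ$ is the category of modules over this algebra. Its geometric fibers are endomorphism algebras of non-zero perfect complexes, so it is a derived Azumaya algebra. Such algebras are \'etale locally Morita trivial \cite{To}.
\end{proof}

\end{document}
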